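\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}[section]
\newenvironment{proof}[1][Proof]{\noindent{\it #1:~}}{\hfill$\Box$\medskip\par}

\title{Finding an even hole in $O(n^2m)$ time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An even hole is an induced cycle whose length is even. We prove two
structure theorems about the holes through a vertex of degree two in a
graph with no even hole. The first says that the edges of these holes are
generated by a local rule on pairs of vertices. The second says that every
vertex has a position of the same parity on all such holes that contain
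it. These theorems give a simple $O(n^2m)$-time algorithm that finds an
even hole in an arbitrary graph, or decides that there is none. The best
bound in the literature is $O(n^5m^2)$, so in terms of the number of
vertices the running time drops from $O(n^9)$ to $O(n^4)$.
\end{abstract}

\section{Introduction}\label{sec:intro}

An induced cycle of length four or more is called a \emph{hole}, and a
graph is \emph{even-hole-free} if all of its holes have odd length. We
write $n$ and $m$ for the numbers of vertices and edges of the input
graph, which we assume has no isolated vertex.

Conforti, Cornu\'ejols, Kapoor and Vu\v{s}kovi\'c \cite{CCKV} showed that
even-hole-free graphs can be recognized in polynomial time; their
algorithm takes about $O(n^{40})$ time. This was improved to $O(n^{31})$
by Chudnovsky, Kawarabayashi and Seymour \cite{CKS}, to $O(n^{19})$ by
da~Silva and Vu\v{s}kovi\'c \cite{dSV}, to $O(n^5m^3)$ by Chang and Lu
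\cite{CL}, and to $O(n^5m^2)$ by Lai, Lu and Thorup \cite{LLT}. Much
faster algorithms are known for subclasses with a simple structure.
Cameron, Chaplick and Ho\`ang \cite{CCH} recognize (pan, even hole)-free
graphs in $O(nm)$ time, and (cap, even hole)-free graphs can be recognized
in $O(n^5)$ time \cite{CSHV}.

In this paper we recognize the whole class in $O(n^2m)$ time, and within
the same bound we find an even hole when there is one. Our algorithm does
not decompose the graph or guess any part of an even hole. It inserts the
vertices one at a time, and for each vertex it computes one closure on
pairs of vertices and runs one bipartiteness test.

Section~\ref{sec:background} contains the definitions, the two known
theorems that we use, and the statements of our results. In
Section~\ref{sec:properties} we prove the structure theorems. The
algorithm is given in Section~\ref{sec:recognition}, and
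Section~\ref{sec:conclusion} lists two open problems.

\section{Background and results}\label{sec:background}

For a set $X$ of vertices, $N[X]$ consists of $X$ and all vertices with a
neighbor in $X$. Two sets $X,Y$ are \emph{anticomplete}, written
$X\perp Y$, if they are disjoint and no edge joins them. Otherwise they
\emph{touch}. We identify a path with its vertex set, but $|P|$ denotes
the number of edges of a path $P$. The subpath between $x$ and $y$ is
$P[x,y]$, and a round bracket excludes that end. A path \emph{through $X$}
is one whose interior lies in $X$. We write $PQ$ for the concatenation of
two paths that share an end or have adjacent ends, each traversed in the
appropriate direction. All congruences are modulo~2.

A vertex is \emph{bisimplicial} if its neighborhood is a union of two
cliques. The first known theorem we need is due to Chudnovsky and Seymour.

\begin{theorem}\label{thm:bisimplicial}{\rm\cite{CS}}
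Every non-null even-hole-free graph has a bisimplicial vertex.
\end{theorem}

The second is the star cutset theorem for wheels. It comes from
\cite{ABCHRS,dSV}, and we use the version stated in
\cite[Section~4]{ACV}. If $c$ is a vertex outside a hole $H$, the
\emph{gaps} of $c$ are the components of $H-N(c)$.

\begin{theorem}\label{thm:wheel}{\rm\cite{ACV}}
Let $H$ be a hole of an even-hole-free graph $G$, and let $c\notin H$ have
at least three neighbors in $H$, pairwise non-adjacent if there are
exactly three. Let $S$ be a gap of $c$, and let $c_1,\ldots,c_k$ be the
neighbors of $c$ in order along the path $H-S$. Then
$N[c]-\{c_2,c_4,\ldots\}$ separates $S$ from $c_2,c_4,\ldots$ and from all
other gaps.
\end{theorem}

A \emph{rooted graph} is a graph $G$ with a specified vertex $v$ that has
exactly two neighbors $a$ and $b$, which are non-adjacent. Paths and sets
are taken in $G-v$ unless $v$ is mentioned. A \emph{route} is an induced
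path from $a$ to $b$. Routes correspond to holes through $v$, so in an
even-hole-free rooted graph every route has odd length.

An ordered pair $(z,u)$ of distinct vertices of $G-v$ is \emph{linked} if
there are disjoint paths from $a$ to $z$ and from $b$ to $u$ with no edge
between them, except possibly $zu$. We may take these paths to be induced.
Thus an edge lies on a route if and only if its ends form a linked pair in
some order. In general graphs it is NP-complete to decide whether two
given vertices lie on a common hole \cite{Bie}. Our first theorem shows
that in even-hole-free graphs linked pairs obey a local rule.

\begin{theorem}\label{thm:exchange}
Let $G$ be an even-hole-free rooted graph, and let $z,u$ be distinct
vertices of $G-v$. Suppose that $z$ has a neighbor $y$, and $u$ has a
neighbor $w$, such that $(y,u)$ and $(z,w)$ are linked pairs of
non-adjacent vertices. Then $(z,u)$ is linked.
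\end{theorem}

Our second theorem implies that the union of all routes is bipartite.

\begin{theorem}\label{thm:parity}
Let $P$ and $Q$ be routes of an even-hole-free rooted graph. Then
$|P[a,z]|\equiv|Q[a,z]|$ for every common vertex $z$ of $P$ and $Q$.
\end{theorem}

From these we obtain the main result of the paper.

\begin{theorem}\label{thm:main}
There is an $O(n^2m)$-time algorithm that finds an even hole in a given
graph, or decides that the graph is even-hole-free.
\end{theorem}

Elimination orderings of even-hole-free graphs have been used before to
compute maximum cliques \cite{ACTV}. Searching over pairs of vertices in
order to find two disjoint paths goes back to the algorithm of Perl and
Shiloach \cite{PS} for acyclic digraphs.

\section{Properties of routes in even-hole-free graphs}\label{sec:properties}

Throughout this section, $G$ is an even-hole-free rooted graph. Every
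statement has a mirror image in which $a$ and $b$ are exchanged, and we
use these freely. For a set $X$, we let $D_b(X)$ be the component of
$G-N[X]$ containing $b$; it is empty if $b\in N[X]$. We define $D_a(X)$ in
the same way.

Every induced cycle of $G$, including every triangle, is odd. This gives
the following standard facts.

\begin{observation}\label{obs:basic}
\begin{enumerate}[(i)]
\item Consecutive neighbors on an induced path of a vertex outside the
path are at odd distance along it. A vertex outside a hole that has two
non-adjacent neighbors in the hole has an odd number of neighbors in it.
\item Let $x,y$ be non-adjacent, and let $X,Y$ be anticomplete connected
sets, avoiding $x$ and $y$, each containing a neighbor of $x$ and a
neighbor of $y$. Then all induced $x$--$y$ paths through $X$ have one
parity, and all those through $Y$ have the other. In particular, there are
no three pairwise anticomplete sets of this kind.
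\end{enumerate}
\end{observation}

We call three sets as in (ii) a \emph{theta} between $x$ and $y$. Part (i)
and Theorem~\ref{thm:wheel} imply the following.

\begin{corollary}\label{cor:gaps}
If two gaps of a vertex $c$ on a hole $H$ lie in the same component of
$G-N[c]$, then $c$ has exactly three neighbors in $H$, and exactly two of
them are adjacent. \hfill$\Box$
\end{corollary}

\subsection{Paths that meet a route}

Our first lemma restricts how a path from $a$ can first reach a part of a
route that can be bypassed.

\begin{lemma}\label{lem:contact}
Let $P$ be a route, let $M$ be an induced path from $a$ to $c$, and let
$u\in P\cap D_b(M)$. If $M-c\perp P[u,b]$, then $c$ has at most one
neighbor in $P[u,b]$.
\end{lemma}
\begin{proof}
Suppose not; then $c\notin P$. Put $D=D_b(M)$. Let $x$ and $y$ be the
neighbors of $c$ in $P[u,b]$ closest to $b$ and to $u$, respectively. Let
$p$ be the last vertex of $P[a,u]$ in $N[M-c]$, and let $g$ be the first
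neighbor of $p$ on $M$. Then $p\notin M$ and $p\neq u$. Replacing $P$ by
the route $M[a,g]P[p,b]$, we may assume that $P[a,p)=M[a,g]$. Put
$X=P(x,b]$, and note that $X\subseteq D$.

If $c$ has a neighbor in $P[a,u]$, then $u$ and $b$ lie in different gaps
of $c$ on the hole $P\cup\{v\}$. By Corollary~\ref{cor:gaps}, that
neighbor is unique and $xy$ is an edge. Hence, if $x$ and $y$ are
non-adjacent, then $c$ has no neighbor in $P[a,u]$, and $|P[y,x]|$ is even
by Observation~\ref{obs:basic}(i).

\medskip\noindent\emph{Case 1: $c$ has no neighbor in $P(p,u]$.}

Then $Y=P(p,y)$ is a non-empty subset of $D$. For two of the vertices
$v,x,y,p$, let $\varepsilon(\cdot,\cdot)$ be the parity of the induced
paths between them through $D$, ignoring the edge $xy$ if it is present.
Put $\alpha=|M|$, and let the first and last neighbors of $p$ on $M$ be at
distances $\gamma$ and $\gamma'$ from $a$ along $M$. Comparing with paths
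through $M$, we get
\[
\varepsilon(v,x)\equiv\varepsilon(v,y)\equiv\alpha+1,\qquad
\varepsilon(v,p)\equiv\gamma+1,\qquad
\varepsilon(p,x)\equiv\varepsilon(p,y)\equiv\alpha+\gamma'+1.
\]
Since $P$ is odd, $\gamma+\gamma'+|P[y,x]|$ is odd. Also,
$\varepsilon(x,y)$ is even if $xy$ is an edge and odd otherwise, so
$\varepsilon(x,y)\equiv|P[y,x]|+1$. It follows that
\begin{equation}\label{eq:four}
\varepsilon(v,y)+\varepsilon(x,p)\not\equiv
\varepsilon(v,p)+\varepsilon(x,y).
\end{equation}

Let $z_1\ldots z_k$ be the interior of a shortest path in $D$ from $X$ to
$Y$. Let $i$ be the least index such that $z_i$ has a neighbor in
$P[p,y]$, and let $j$ be the greatest index such that $z_j$ has a neighbor
in $P[x,b]$. Suppose $j\le i$. Join each of $v,x$ to $z_j$ by an induced
path through $X\cup\{z_1,\ldots,z_j\}$, and join $z_i$ to each of $p,y$ by
an induced path through $\{z_i,\ldots,z_k\}\cup Y$. Together with
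$z_j\ldots z_i$, these give four induced paths through $D$, whose lengths
contradict \eqref{eq:four}.

So $j>i$. By the choice of the path, $z_j$ is adjacent to $x$, and $z_i$
is adjacent to $p$ or $y$. Put $X'=X\cup\{z_1,\ldots,z_i\}$ and
$Y'=Y\cup\{z_j,\ldots,z_k\}$. If $xy$ is an edge, replace $P[p,x]$ by an
induced path through $Y'$. Since $\varepsilon(p,x)\equiv\varepsilon(p,y)$,
the result is an even route. So $x$ and $y$ are non-adjacent.

If $z_i$ is not adjacent to $y$, then an induced $x$--$p$ path through
$X'$ forms an even hole with $P[p,y]$ and $c$. So $z_iy$ is an edge. As
there is no hole of length four, $z_ix$ and $z_jy$ are not edges. If
$j>i+1$, then $X',Y',\{c\}$ is a theta between $x$ and $y$. If $j=i+1$,
then an induced $x$--$z_i$ path through $X'$ forms one hole with $z_j$ and
another with $y$ and $c$, and their lengths differ by one. This finishes
Case~1.

\medskip\noindent\emph{Case 2: $c$ has a neighbor $s$ in $P(p,u]$.}

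Now the neighbors of $c$ in $P$ are $s,y,x$, the path $P[s,y]$ is odd, and
$xy$ is an edge. Take a shortest path in $D$ from $P(s,y)$ to a vertex $d$
that has a neighbor in $P-P[s,y]$, and let $Y$ be its union with $P(s,y)$.
Let $Q_s$ and $Q_y$ be induced paths through $Y$ from $s$ and from $y$ to
$d$.

Suppose $d$ has a neighbor in $X$. Extend $Q_s$ and $Q_y$ by a common path
through $X$ to $v$. Since $c$ is the only neighbor of $s$, and of $y$, in
$M$, we get $|Q_s|\equiv|Q_y|$. Now extend them by a common path through
$X$ to $x$. The first extension forms an induced cycle with $c$, so it is
odd. The second forms an induced cycle with the edge $xy$, so it is even.
This is a contradiction, and so $d$ has no neighbor in $X$.

Suppose $d$ is adjacent to $x$. Then the path $Q_sx$ is odd, and so $d$ is
not adjacent to $s$. If $d$ has no neighbor in $P[a,s)$, then replacing
$P[s,x]$ by $Q_sx$ gives an even route. Otherwise let $f$ be its last
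neighbor in $P[a,s)$. The path $P[s,f]\,d\,x$ also forms a hole with $c$,
so it is odd. Then $P[s,f]\,d$ and $Q_s$ form an even hole.

So all neighbors of $d$ in $P-P[s,y]$ lie in $P[p,s)$. If $f$ is the first
of them, then Case~1 applies to the route $P[a,f]Q_yP[y,b]$, with $d$ in
place of $u$.
\end{proof}

The next lemma concerns a hole that is attached to a route along one edge.

\begin{lemma}\label{lem:ladder}
Let $AB$ be a route, where $A$ runs from $a$ to $s$, $B$ runs from $b$ to
$t$, and $st$ is an edge. Let $y_0y_1\ldots y_k$ be a hole with $y_0=s$
and $y_k=t$, such that $Y=\{y_1,\ldots,y_{k-1}\}$ is anticomplete to
$(A\cup B)-\{s,t\}$. Then $y_1\notin D_a(B)$ or $y_{k-1}\notin D_b(A)$.
\end{lemma}
\begin{proof}
Take a counterexample in which $G$ has as few vertices as possible. Note
that $k\ge4$ is even. Put $\alpha=|A|$, so that $|B|\equiv\alpha$.

Take an induced path from $a$ to $y_1$ in $D_a(B)$. Let $p$ be its last
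vertex in $N[A-s]$, and let $e$ be its first vertex, from $p$ on, with a
neighbor in $Y$. Let $L$ follow $A$ from $a$ to the first neighbor of $p$,
and then follow this path from $p$ to $e$. Let $K$ follow $A$ backwards
from $s$ until it meets a neighbor of $p$, and then step to $p$. Let $i<k$
be the largest index such that $ey_i$ is an edge. In the mirror image,
define $R,q,f$ corresponding to $L,p,e$, and let $j>0$ be the smallest
index such that $fy_j$ is an edge. Both $P=L\,y_i\ldots y_{k-1}B$ and
$A\,y_1\ldots y_jR$ are routes, so
\[
|L|\equiv\alpha+i,\qquad |R|\equiv\alpha+j.
\]

We claim that $L$ has one of the following two types.
\begin{itemize}
\item Type 1: $i=1$, and $e$ is the unique neighbor of $s$ in $L$.
\item Type 2: $i>1$, and $s$ has no neighbor in $L(p,e]$.
\end{itemize}
If $s$ has no neighbor in $P(p,t)$, then $L$ has type 2. Otherwise $b$ and
$y_{k-1}$ lie in different gaps of $s$ on $P\cup\{v\}$, and both are in
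$D_b(A)$. By Corollary~\ref{cor:gaps}, $s$ has exactly two neighbors in
$P-t$, and they are adjacent. Let $h$ be the later one. If $h\ne y_1$,
then the hole formed by $s$ and $P[h,t]$ gives a counterexample in
$G-y_1$. So $h=y_1$, and $L$ has type 1. The path $R$ has one of the two
mirror types.

Suppose $L$ has type 2. The hole formed by $K$, $L[p,e]$ and
$y_i,\ldots,y_k$ shows that
\begin{equation}\label{eq:odd}
|K|+|L[a,p]|+\alpha\equiv1.
\end{equation}
If $y_{i'}$ is the first neighbor of $e$ in $Y$, then $K$, $L[p,e]$ and
$y_{i'},\ldots,y_1$ also form an induced cycle, and so $i-i'$ is odd. In
particular, $e$ has a neighbor in $Y-\{y_1,y_{k-1}\}$.

\medskip\noindent\emph{Case 1: $L$ and $R$ both have type 2.}

Put $T=L[p,e]\cup Y$, and let $w$ be the first vertex of $R$ with a
neighbor in $T$; it lies in $R[q,f]$. Suppose $w$ has a neighbor in $T-p$.
If $w$ has a neighbor in $Y$, then $w=f$. So in any case $w$ has a
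neighbor in $T-\{p,y_1,y_{k-1}\}$. The sets $T-\{y_1,y_{k-1}\}$ and
$T-\{p,y_{k-1}\}$ are connected. Let $Q_1$ be an induced $p$--$w$ path
through the first, and let $Q_2$ be an induced $s$--$w$ path through the
second. The routes $L[a,p]Q_1R[w,b]$ and $AQ_2R[w,b]$ show that
$|L[a,p]|+|Q_1|\equiv\alpha+|Q_2|$. An induced $w$--$t$ path in
$R[b,w]\cup B$, together with the edge $ts$, completes both $KQ_1$ and
$Q_2$ to induced cycles. So $|K|+|Q_1|\equiv|Q_2|$. These two congruences
contradict \eqref{eq:odd}.

Hence $p$ is the only neighbor of $w$ in $T$. Now $p$ is the first vertex
of $L$ with a neighbor in $R[q,f]\cup Y$, and by symmetry its only
neighbor there is $q$. So $w=q$. If $s$ and $p$ are non-adjacent, then the
interior of $K$, the set $T-\{p,y_{k-1}\}$ and the set $B\cup\{q\}$ form a
theta between them. So $sp$ is an edge, and by symmetry so is $tq$. Then
$s,p,q,t$ form a hole of length four.

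\medskip\noindent\emph{Case 2: one of $L,R$, say $L$, has type 1.}

If $L\perp R$, then $L\,y_1\ldots y_jR$ is an even route. So $L[p,e]$
touches $R[q,f]$.

Suppose first that $R$ has type 1, or that $qt$ is not an edge, or that
$L$ touches $R(q,f]$. Then $L[p,e]\cup R[q,f]$ contains an induced
$e$--$f$ path whose interior is anticomplete to the hole. If $y_{j'}$ is
the last neighbor of $f$ among $y_1,\ldots,y_k$, then $j'-j$ is odd. The
$e$--$f$ path forms an induced cycle with $y_1\ldots y_j$, and another
with $y_{j'}\ldots y_ky_0$. One of these cycles is even.

So $R$ has type 2, $qt$ is an edge, and $q$ has a neighbor in $L[p,e]$.
Let $h$ be the first such neighbor. We have $h\ne e$, since otherwise
$e,s,t,q$ form a hole. The mirror image of \eqref{eq:odd} gives
$|R[b,q]|\equiv\alpha$, and so the route $L[a,h]R[q,b]$ gives
$|L[a,h]|\equiv\alpha$. Thus $L[h,e]$ is odd. The path $KL[p,h]$ is
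completed to an induced cycle by the even path $L[h,e]\,s$, and also by
the odd path $h\,q\,t\,s$. This is a contradiction.
\end{proof}

\subsection{Forks and frames}

Both structure theorems compare two paths from $a$ with two paths from
$b$. We now set up the language for this.

A \emph{fork} at $a$ consists of a connected set $C$ containing $a$, two
distinct vertices $s,p\notin C$, and three induced paths through $C$: from
$a$ to $s$, from $a$ to $p$, and from $s$ to $p$. (The last is a single
edge if $s$ and $p$ are adjacent.) We denote the fork by $(C,s,p)$. It is
\emph{odd} or \emph{even} according to the total length of its three
paths.

A \emph{frame} consists of a fork $(C_a,s,p)$ at $a$ and a fork
$(C_b,t,q)$ at $b$, where $C_a\perp C_b\cup\{t,q\}$ and
$C_b\perp\{s,p\}$. A \emph{strand} is an induced path from $\{s,p\}$ to
$\{t,q\}$ whose interior is anticomplete to $C_a\cup C_b$. Two strands are
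\emph{parallel} if they are disjoint and no edge joins them, except
possibly $sp$ and $tq$.

\begin{observation}\label{obs:strands}
If both forks of a frame are odd, then no two strands are parallel.
\end{observation}
\begin{proof}
Suppose two strands are parallel. Each extends to a route along paths of
the forks. The two strands also form a hole with the $s$--$p$ path and the
$t$--$q$ path. The total length of these two routes and this hole is odd.
But it counts each strand twice and each of the six paths once, so it is
even.
\end{proof}

\begin{lemma}\label{lem:fork}
Let $P$ be a route, and let $(C,s,p)$ be a fork at $a$ whose paths from
$a$ to $s$ and to $p$ are $M$ and $P[a,p]$. Suppose that $C\perp P(p,b]$,
that $u\in P(p,b]\cap D_b(M)$, and that $s$ has a neighbor in $P[u,b]$.
Then $s$ has exactly one neighbor in $P(p,b]$, and the fork is odd.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:contact}, $s$ has a unique neighbor $s'$ in $P[u,b]$. So
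$MP[s',b]$ is a route. Suppose $s$ has a neighbor in $P(p,u)$, and let $h$
be the last one. Then $h\in D_a(P[s',b])$ and $P[u,s')\subseteq D_b(M)$,
so the hole formed by $s$ and $P[h,s']$ contradicts
Lemma~\ref{lem:ladder}. This proves the first statement.

Now the $s$--$p$ path $K$ of the fork forms a hole with $P[p,s']$, so
$|K|\equiv|P[p,s']|$. Comparing the two routes gives
$|M|+1\equiv|P[a,p]|+|P[p,s']|$. Hence the fork is odd.
\end{proof}

\subsection{Structure theorems}

\begin{proof}[Proof of Theorem~\ref{thm:exchange}]
Suppose $(z,u)$ is not linked. If $z=a$, we could append $u$ to the path
from $b$ to $w$. So $z\neq a$, and similarly $u\neq b$. A \emph{system}
consists of sets $U,W$ and induced paths $A,L,B,R$ such that:
\begin{enumerate}[(a)]
\item $U$ and $W$ are disjoint and connected, $z\in U$, $u\in W$, and no
edge joins $U$ and $W$, except possibly $zu$;
\item $A$ and $L$ start at $a$ and avoid $U$, and in each of them the last
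vertex, and no other, has a neighbor in $U$;
\item $B$ and $R$ start at $b$ and avoid $W$, and in each of them the last
vertex, and no other, has a neighbor in $W$;
\item $A\perp R\cup W$ and $B\perp L\cup U$.
\end{enumerate}
There is a system with $U=\{z\}$ and $W=\{u\}$. Indeed, $A$ and $R$ can be
taken as initial parts of the paths for $(y,u)$, and $L$ and $B$ as
initial parts of the paths for $(z,w)$. In every system $A$ touches $B$,
for otherwise $(z,u)$ is linked.

Choose a system with $U\cup W$ as large as possible. Subject to this,
minimize the sum of the numbers of vertices of $A\cup L$ and of $B\cup R$.
Let $\ell$ and $r$ be the last vertices of $L$ and $R$. We have
$\ell\ne a$, since otherwise $A=L\perp B$. If $\ell\notin N[W]$, we could
add $\ell$ to $U$ and shorten $A$ and $L$. So $\ell\in N[W]$, and
similarly $r\in N[U]$.

\medskip\noindent\emph{The frame.}
Let $C_a$ be the component of $(A\cup L)-N[B\cup R\cup W]$ containing $a$,
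and let $C_b$ be the component of $(B\cup R)-N[A\cup L\cup U]$ containing
$b$. The set $C_a$ does not contain $\ell$. It does not contain the last
vertex of $A$ either, since otherwise we could replace $A$ by a path
anticomplete to $B$. So $C_a\perp U$, and similarly $C_b\perp W$.

Let $s$ and $p$ be the last vertices of $A$ and $L$ in $N[C_a]$, and let
$t$ and $q$ be the last vertices of $B$ and $R$ in $N[C_b]$. Replace the
part of each path before this vertex by a path in $C_a$ or $C_b$, keeping
the path induced. The result is a system. By minimality, $A\cup L$ and
$B\cup R$ are unchanged. None of $s,p,t,q$ lies in $C_a\cup C_b$, so (d)
shows that
\[
s,\ p,\ t,\ q\ \text{ have neighbors in }\ B,\ R\cup W,\ A,\ L\cup U,
\ \text{ respectively.}
\]
In particular, $s\neq p$ and $t\neq q$. Choosing any induced $s$--$p$ path
through $C_a$ and $t$--$q$ path through $C_b$, we obtain a frame. Put
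$C=C_a\cup\{v\}\cup C_b$.

Consider a route that follows $L$ to its first vertex with a neighbor in
$W$, passes through $W$, and ends with $B$. Since
$W\subseteq D_b(A)$, Lemma~\ref{lem:fork} shows that $s$ has a unique
neighbor $s'$ in $B$, and that the fork at $a$ is odd. Moreover, $s$ has
no neighbor in $L(p,\ell]$. Otherwise, there is a hole containing the edge
$ss'$ whose other vertices lie in $L(p,\ell]\cup W\cup(B-B[b,s'])$, and it
contradicts Lemma~\ref{lem:ladder} for the route $A[a,s]B[s',b]$. By
symmetry, $t$ has a unique neighbor $t'$ in $A$ and no neighbor in
$R(q,r]$, and the fork at $b$ is odd. By Observation~\ref{obs:strands}, no
two strands are parallel.

There are strands $S_L$ and $S_R$ from $p$ to $q$ through
$L(p,\ell]\cup U$ and through $R(q,r]\cup W$, respectively. We also note
the following.
\begin{itemize}
\item[$(*)$] If $p$ and $q$ are non-adjacent, then
$F=U\cup W\cup L(p,\ell]$ or its mirror image $U\cup W\cup R(q,r]$ is
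connected.
\end{itemize}
Otherwise $\ell=p$, $r=q$ and $U\perp W$, and then $U,W,C$ is a theta
between $p$ and $q$.

\medskip\noindent\emph{Case 1: $st$ is an edge.}

Neither $S_L$ nor $S_R$ is parallel to the strand $st$. Hence $p$ and $q$
are non-adjacent, $s$ has a neighbor in $U$, and $t$ has a neighbor in
$W$. By $(*)$ and symmetry, we may assume $F$ is connected. The neighbors
of $s$ in $F$ lie in $U\subseteq D_a(B)$, and those of $t$ lie in
$W\subseteq D_b(A)$. So a hole in $F\cup\{s,t\}$ containing $st$
contradicts Lemma~\ref{lem:ladder}.

\medskip\noindent\emph{Case 2: $st$ is not an edge.}

Then $t'$ comes after $s$ on $A$, and $s'$ comes after $t$ on $B$. So $s$
has no neighbor in $U$, and $t$ has none in $W$. The strand $A[s,t']\,t$
is not parallel to $S_R$, so $p$ has a neighbor in $A(s,t']$. Similarly,
$q$ has a neighbor in $B(t,s']$.

The sets $A(s,t']$ and $B(t,s']$ touch, since otherwise they form with $C$
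a theta between $s$ and $t$. If $pq$ is an edge, then there is a hole
containing $pq$ whose other vertices lie in these two sets. The next
vertex after $p$ is in $A\subseteq D_a(R)$, and the one before $q$ is in
$B\subseteq D_b(L)$. This contradicts Lemma~\ref{lem:ladder} for the route
$L[a,p]R[q,b]$. So $p$ and $q$ are non-adjacent, and by $(*)$ and symmetry
we may assume $F$ is connected.

If $s'$ and $q$ are non-adjacent, then
\[
C\cup\{s\},\qquad B(t,s'),\qquad F\cup(B-B[b,s'])
\]
form a theta between them. So $s'q$ is an edge. Consider a route that
begins with $A$, passes through $U$ to the first vertex of $R$ with a
neighbor in $U$, and follows $R$ to $b$. It contains the neighbors $s$ and
$q$ of $s'$. The set $L\cup U$ joins the gap of $s'$ containing $a$ to the
gap meeting $U$. By Corollary~\ref{cor:gaps}, the only neighbors of $s'$
in $A$ are $s$ and possibly the next vertex $s^+$. Let $e$ be the last
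neighbor of $p$ in $A(s,t']$.

Suppose $s's^+$ is an edge. If $e\neq s^+$, then the mirror image of
Lemma~\ref{lem:contact} fails for the route $A[a,t']B[t,b]$, the path
$R[b,q]\,s'$ and the vertex $e$. If $e=s^+$, then comparing this route
with $L[a,p]A[s^+,t']B[t,b]$ gives $|L[a,p]|\equiv|A[a,s]|$. But then the
routes $A[a,s]\,s'\,R[q,b]$ and $L[a,p]\,s^+s'\,R[q,b]$ have different
parities.

So $s$ is the only neighbor of $s'$ in $A$. Observation~\ref{obs:basic}(i),
applied to the hole of the route $A[a,t']B[t,b]$, shows that $s't$ is not
an edge. If $e\ne s^+$, then the strands $s\,s'q$ and $p\,A[e,t']\,t$ are
parallel. So $e=s^+$. Let $c$ be the first vertex of $A(s,t']$ with a
neighbor in $B[b,s']$. Apply Lemma~\ref{lem:contact} to the route
$P=A[a,s]B[s',b]$, the path $L[a,p]A[s^+,c]$, and the vertex $s'$, which
is joined to $b$ by $R[b,q]$. We find that $c$ has a unique neighbor $c'$
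in $B[b,s']$, and $c'\ne s'$. Now $A[s^+,c]$ and the interiors of the two
arcs of the hole $P\cup\{v\}$ between $s$ and $c'$ form a theta. This
final contradiction proves the theorem.
\end{proof}

For the parity theorem we need one more observation.

\begin{observation}\label{obs:triangle}
Let $y_1,y_2,z$ form a triangle. For $i=1,2$, let $S_i$ be an induced path
from $z$ to $x_i\neq z$ that avoids $y_1$ and $y_2$. Suppose that the
neighbors of $y_i$ in $S_i$ are its two ends, and that $y_i$ has no
neighbor in $S_{3-i}-z$. Then no connected set containing neighbors of
both $x_1$ and $x_2$ is anticomplete to
$\{y_1,y_2\}\cup(S_1-x_1)\cup(S_2-x_2)$.
\end{observation}
\begin{proof}
Let $X$ be such a set. The vertices $x_1,x_2$ are distinct, and they are
non-adjacent as there is no hole of length four. The path $x_1y_1y_2x_2$
is odd, so an induced $x_1$--$x_2$ path $Q$ through $X$ is even. If
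$S_1-z$ touches $S_2-z$, then there is an $x_1$--$x_2$ path in their
union, and its interior forms a theta with $X$ and $\{y_1,y_2\}$.
Otherwise the odd paths $S_1$ and $S_2$ form an even hole with $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Suppose there are routes $AR$ and $LB$, where $A,L$ run from $a$ to $z$,
$R,B$ run from $b$ to $z$, and $|A|\not\equiv|L|$. Choose them to minimize
the sum of the numbers of vertices of $A\cup L$ and of $B\cup R$. Clearly
$z\notin N[\{a,b\}]$.

Let $C_a$ be the component of $(A\cup L)-N[B\cup R]$ containing $a$, and
let $C_b$ be the component of $(B\cup R)-N[A\cup L]$ containing $b$. Let
$s,p$ be the last vertices of $A,L$ in $N[C_a]$, and let $t,q$ be the last
vertices of $B,R$ in $N[C_b]$. None of them is $z$. As in the previous
proof, we may assume that the parts of the paths before these vertices lie
in $C_a$ or $C_b$. Each replacement preserves parity, because it turns a
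route into a route.

The vertex $s$ has a neighbor in $B-z$. Otherwise $s$ is adjacent to $z$,
and $AB$ is an even route. Likewise $p,t,q$ have neighbors in $R-z$, $A-z$
and $L-z$, respectively. So we again have a frame. Call each of $s,p,t,q$
\emph{short} if it is adjacent to $z$, and \emph{long} otherwise. The four
vertices play symmetric roles, and we record two facts for $s$.

\begin{enumerate}[(A)]
\item If $s$ is long, then it has exactly one neighbor in $B$ and none in
$L(p,z]$, and the fork at $a$ is odd.
\item If $s$ is short, then its neighbors in $B$ are $t$ and $z$, and it
has at most one neighbor in $L-z$. If also $t$ is long, then $s$ is
adjacent to the neighbor of $z$ on $L$. If also $p$ is long, then $s$ has
a neighbor in $L(p,z)$.
\end{enumerate}

Fact (A) is Lemma~\ref{lem:fork}, applied to the route $LB$ with $u=z$.
For (B), let $s$ be short. The neighbor of $t$ in $A-z$ must be $s$.
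Comparing the routes $A[a,s]B[t,b]$ and $LB$ shows that $B[t,z]$ is odd.
So $s$ has an even number of neighbors in $B$. On the hole $LB\cup\{v\}$,
number the neighbors of $s$ starting from $t$, which is an end of the gap
containing $b$. Then $z$ gets an even number, and $R$ joins $b$ to $z$
without using any other vertex of $N[s]$. By Theorem~\ref{thm:wheel} and
Observation~\ref{obs:basic}(i), $s$ has at most three neighbors in this
hole, and two of them are adjacent. This gives the first two sentences of
(B). If $s$ has no neighbor in $L(p,z)$, then the $s$--$p$ path of the
fork forms an induced cycle with $L[p,z]$. Since $|L|\equiv|A[a,s]|$, the
fork is even, and so $p$ is short by (A). This proves (B).

Suppose all four vertices are long. Then both forks are odd, and by (A)
the $s$--$t$ strand through $A$ is parallel to the $p$--$q$ strand through
$R$. This contradicts Observation~\ref{obs:strands}. By symmetry, two
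cases remain.

\medskip\noindent\emph{Case 1: $s$ and $p$ are both short.}

By (B), $st$ and $pq$ are edges. If $sp$ is not an edge, then (B) shows
that $t$ and $q$ are short. The edges $st$ and $pq$ form a hole with the
$s$--$p$ and $t$--$q$ paths of the forks, and $z$ has exactly four
neighbors in it. This contradicts Observation~\ref{obs:basic}(i). So
$s,p,z$ form a triangle. Now the paths $B[z,t]$ and $R[z,q]$ and the set
$C_b$ contradict Observation~\ref{obs:triangle}.

\medskip\noindent\emph{Case 2: $s$ is short, $p$ is long, and at least one
of $t,q$ is long.}

Both forks are odd, and $st$ is an edge. Let $p'$ be the unique neighbor
of $p$ in $R$. The strand $p\,R[p',q]$ is not parallel to $st$, so $t$ has
a neighbor $x_2$ in $R(q,p']$. By (A), $t$ is short, and so $q$ is long.
Let $q'$ be the unique neighbor of $q$ in $L$. In the same way, $s$ has a
neighbor $x_1$ in $L(p,q']$. By (B), $x_1$ is the only neighbor of $s$ in
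$L-z$, and $x_2$ is the only neighbor of $t$ in $R-z$.

If $x_1\neq q'$, then $L[x_1,q')$, $L(q',z]$ and
$C_a\cup C_b\cup\{v,q\}$ form a theta between $s$ and $q'$. So $x_1=q'$,
and similarly $x_2=p'$. Now the triangle $s,t,z$, the paths $L[z,x_1]$ and
$R[z,x_2]$, and the set $L[a,p]\cup\{v\}\cup R[b,q]$ contradict
Observation~\ref{obs:triangle}.
\end{proof}

\section{A recognition algorithm for even-hole-free graphs}\label{sec:recognition}

We first give a test for rooted graphs, and then apply it once for each
vertex of the input graph.

\subsection{Testing a rooted graph}

The test is Algorithm~\ref{alg:pairs}, which we call PAIRS. Its input is
any rooted graph.

\begin{algorithm}
\caption{PAIRS}\label{alg:pairs}
\begin{algorithmic}
\STATE $T\leftarrow\emptyset$
\WHILE{some pair $(z,u)\notin T$ of distinct vertices of $G-v$ satisfies both\\
\quad (i) $z=a$, or $z$ has a neighbor $y$, not adjacent to $u$, with $(y,u)\in T$;\\
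\quad (ii) $u=b$, or $u$ has a neighbor $w$, not adjacent to $z$, with $(z,w)\in T$\\}
\STATE add $(z,u)$ to $T$
\ENDWHILE
\STATE let $G_T$ be the subgraph formed by the edges $zu$ with $(z,u)\in T$
\IF{$G_T$ has a walk of even length from $a$ to $b$}
\STATE reject
\ELSE
\STATE accept
\ENDIF
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:pairs}
PAIRS runs in $O(n(n+m))$ time. It rejects if $G$ has an even route, and
it accepts if $G$ is even-hole-free.
\end{lemma}
\begin{proof}
We keep an adjacency matrix, and for each pair two flags recording whether
(i) and (ii) hold. When a non-adjacent pair $(z,u)$ enters $T$, we set one
flag for each neighbor of $z$ and one for each neighbor of $u$. A pair
enters $T$ when both its flags are set. Summing $d(z)+d(u)+1$ over all
pairs gives $O(n(n+m))$. The final test is a breadth-first search.

In any rooted graph, every linked pair enters $T$, by induction on the
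total length of its two paths. Hence every route is a path of $G_T$, and
an even route causes rejection.

Now let $G$ be even-hole-free. Then every pair that enters $T$ is linked,
by induction on the order of entry. This is immediate if $z=a$ or $u=b$,
and otherwise it is Theorem~\ref{thm:exchange}. So every edge of $G_T$
lies on a route. Color each vertex of $G_T$ with the parity of its
distance from $a$ along a route. By Theorem~\ref{thm:parity} this is well
defined. It is a proper coloring in which $a$ and $b$ get different
colors, so PAIRS accepts.
\end{proof}

The lemma makes no claim about graphs that have even holes but no even
route. This is to be expected, since deciding whether an even hole passes
through a given vertex is NP-complete \cite{Bie}.

Let $x$ be a bisimplicial vertex of a graph $G$, and partition $N(x)$ into
two possibly empty cliques $K_a$ and $K_b$. Form the rooted graph $G^x$ by
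replacing $x$ with a path $a\,v\,b$, and joining $a$ to all of $K_a$ and
$b$ to all of $K_b$.

\begin{lemma}\label{lem:insert}
Let $x$ be a bisimplicial vertex of $G$ such that $G-x$ is even-hole-free.
Then PAIRS accepts $G^x$ if and only if $G$ is even-hole-free.
\end{lemma}
\begin{proof}
An even hole of $G$ contains $x$, one vertex of $K_a$ and one vertex of
$K_b$. It therefore gives an even route of $G^x$, and PAIRS rejects.

Suppose $G$ is even-hole-free, and let $H$ be a hole of $G^x$ that meets
$\{a,v,b\}$. Since $K_a$ and $K_b$ are cliques, $H$ contains $a,v,b$ and
exactly one vertex of each clique. If these two vertices are adjacent,
then $H$ has length five. Otherwise, contracting $a\,v\,b$ to $x$ gives a
hole of $G$ that is shorter by two. So $G^x$ is even-hole-free, and PAIRS
accepts.
\end{proof}

\subsection{Detecting and finding an even hole}

An ordering $x_1,\ldots,x_n$ of the vertices is \emph{bisimplicial} if
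each $x_i$ is bisimplicial in $G_i=G[\{x_1,\ldots,x_i\}]$.

\medskip
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We can test whether a vertex $x$ is bisimplicial in $O(d(x)^2)$ time, by
two-coloring the complement of its neighborhood. So all vertices can be
tested in $O(nm)$ time. Delete bisimplicial vertices one at a time for as
long as possible; this takes $O(n^2m)$ time. If some vertices remain, then
$G$ has an even hole by Theorem~\ref{thm:bisimplicial}.

Otherwise we have a bisimplicial ordering. Run PAIRS on $G_i^{x_i}$ for
$i=1,2,\ldots$, stopping at the first rejection. By
Lemma~\ref{lem:insert}, this happens at the least $i$ for which $G_i$ has
an even hole, and there is no rejection if $G$ is even-hole-free. This
solves the decision problem in $O(n^2m)$ time.

Suppose there is a rejection at step $i$. Every even hole of $G_i$
contains $x_i$, so Lemma~\ref{lem:insert} applies to every induced
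subgraph of $G_i$ containing $x_i$. Consider the other vertices in turn,
and delete each one whose deletion leaves an even hole. After fewer than
$n$ further calls to PAIRS, what remains is an even hole. Thus we can find
an even hole, if there is one, in any graph with a bisimplicial ordering.

It remains to find an even hole when the first stage stops early. To
\emph{peel} a graph, delete its vertices one at a time, taking a
bisimplicial vertex whenever there is one, and otherwise a vertex of our
choice. Peel $G$. Let $H_1$ be the graph at the last moment when a choice
was needed, and let $y_1$ be the vertex chosen. Then $H_1$ has an even
hole, and $H_1-y_1$ has a bisimplicial ordering. If $H_1-y_1$ has an even
hole, we find it as above. So we may assume that every even hole of $H_1$
contains $y_1$.

Now peel $H_1$, always choosing a neighbor of $y_1$. This is possible,
because a non-null induced subgraph of $H_1$ with no bisimplicial vertex
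has an even hole, and so contains $y_1$ with degree at least three. As
before, we either find an even hole, or obtain an induced subgraph $H_2$
and a neighbor $y_2$ of $y_1$, such that $H_2$ has even holes and all of
them contain $y_2$. Peel $H_2$, always choosing a neighbor of $y_1$ other
than $y_2$, to obtain $H_3$ and $y_3$ in the same way. Every even hole of
$H_3$ contains the path $y_2y_1y_3$. Delete all other neighbors of $y_1$
from $H_3$. The resulting graph still has an even hole. It also has a
bisimplicial ordering, since $y_1$ has degree two and the rest of the
graph is even-hole-free. So we can find an even hole in it.

We have used a constant number of $O(n^2m)$-time steps, which proves the
theorem.
\end{proof}

\section{Conclusion and open problems}\label{sec:conclusion}

We have shown that the holes through a bisimplicial vertex can be checked
in $O(nm)$ time once the rest of the graph is known to be even-hole-free.
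Our algorithm repeats this check for each vertex, and shares no work
between the repetitions. It is natural to ask whether the bound of
\cite{CCH} for (pan, even hole)-free graphs holds for the whole class.

\begin{problem}
Can even-hole-free graphs be recognized in $O(nm)$ time?
\end{problem}

The algorithm of \cite{CKS} also allows weights $0$ and $1$ on the edges.
Our proofs use the absence of holes of length four, so they do not extend
directly to that setting.

\begin{problem}
Can an induced cycle of even weight be found in $O(n^2m)$ time?
\end{problem}

\end{document}
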